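\documentclass[11pt,oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}_{q}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\n}[1]{\left\Vert #1\right\Vert}

\begin{document}

\title[Optimal Lifting via Kakeya Sets]{Optimal Lifting for the Projective Action of \texorpdfstring{$\SL_{N}(\Z)$}{SLN(Z)} via Kakeya Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kamber and Lavner proved that for a large prime $q$, almost every pair of points of the projective plane over $\F$ is joined by a matrix in $\SL_3(\Z)$ with entries of size at most $q^{1/3+\epsilon}$. We give a short elementary proof. A reduced lattice basis handles one target point, Dvir's Kakeya argument passes from that point to a positive proportion of all pairs, and the Margulis expander gives almost all pairs. The proof works for every $\SL_N(\Z)$, $N\ge3$, with the optimal exponent $1/N$, and $q^{\epsilon}$ may be replaced by any function tending to infinity.
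\end{abstract}

\maketitle

\section{Introduction}

The study of optimal lifting began with the following theorem of Sarnak (\cite{Sarnak}). Throughout, $\n{\cdot}_\infty$ is the largest absolute value of an entry of a matrix or a vector.

\begin{thm}[Sarnak]\label{thm:Sarnak}
Fix $\epsilon>0$. As $q\to\infty$, the matrices $\gamma\in\SL_2(\Z)$ with $\n{\gamma}_\infty\le q^{3/2+\epsilon}$ represent a proportion $1-o_\epsilon(1)$ of the elements of $\SL_2(\Z/q\Z)$.
\end{thm}

Now let $N\ge3$ and $\Gamma=\SL_N(\Z)$. For a prime $q$, let $P_q=P^{N-1}(\F)$ be the set of lines through the origin in the space $\F^N$ of column vectors. The group $\Gamma$ acts on $P_q$ by reduction modulo $q$. Constants, including those implied by $\ll$, $\asymp$ and $O(\cdot)$, depend only on the dimension.

Our purpose is to give a simple proof of the main theorem of Kamber and Lavner (\cite[Theorem~1.3]{KL}).

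\begin{thm}[Kamber--Lavner]\label{thm:KL}
Let $N=3$, fix $\epsilon>0$, and let $q\to\infty$ through the primes. One can find $Y\subset P_q$, and $Z_x\subset P_q$ for each $x\in Y$, all of size at least $(1-o_\epsilon(1))|P_q|$, with the following property. Whenever $x\in Y$ and $y\in Z_x$, some $\gamma\in\SL_3(\Z)$ satisfies $\gamma x=y$ and $\n{\gamma}_\infty\le q^{1/3+\epsilon}$.
\end{thm}

The argument gives more at no extra cost. Write
\[
E_T=\left\{(x,y)\in P_q\times P_q:\ \gamma x=y\text{ for some }\gamma\in\Gamma\text{ with }\n{\gamma}_\infty\le T\right\}.
\]

\begin{thm}\label{thm:main}
For every $N\ge3$ there is $\tau>0$ such that for every prime $q$ and every $K\ge1$,
\[
1-\frac{|E_{Kq^{1/N}}|}{|P_q|^2}\ll K^{-\tau}+q^{-1}.
\]
\end{thm}

To recover Theorem~\ref{thm:KL}, take $N=3$ and $K=q^\epsilon$, so that the left hand side is some $\beta=o_\epsilon(1)$. Put $Z_x=\{y:(x,y)\in E_{q^{1/3+\epsilon}}\}$, and let $Y$ consist of those $x$ with $|Z_x|\ge(1-\sqrt\beta)|P_q|$. Markov's inequality gives $|Y|\ge(1-\sqrt\beta)|P_q|$.

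The scale $q^{1/N}$ cannot be lowered, because $|P_q|\asymp q^{N-1}$ and $\Gamma$ has $\asymp T^{N(N-1)}$ elements of norm at most $T$ (\cite{DRS}). The exponent $1/N$ is the one predicted in \cite[Section~5]{KV}.

Let $\boldsymbol1\in P_q$ be the line spanned by the last standard basis vector $e_N$. Kamber and Lavner observe that for $N=3$ this point is a bad \emph{source}: reaching most points from it takes norm at least about $q^{2/3}$. We start from the fact that it is a good \emph{target}. Indeed, $\gamma x=\boldsymbol1$ says only that the first $N-1$ rows of $\gamma$ lie in a certain lattice of index $q$, and such a lattice typically has a basis of size $q^{1/N}$. The next theorem shows that an average target is, up to a constant, as good as this one.

\begin{thm}\label{thm:Kakeya}
Let $\Sigma$ be any set of linear maps $\F^n\to\F^n$, and write $\Sigma v=\{\sigma v:\sigma\in\Sigma\}$. Let $0<\delta\le1$, and suppose that $|\Sigma u|\ge\delta q^n$ for one vector $u\in\F^n$. Then
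\[
\sum_{v\in\F^n}|\Sigma v|\ge\frac{\delta^{n+1}}{(n+1)!}\,q^{2n}.
\]
\end{thm}

We now compare this with earlier work. The proof in \cite{KL} counts, by a case analysis, the fixed points on $P_q$ of all $\gamma$ with $\n{\gamma}_\infty\n{\gamma^{-1}}_\infty\le T$. It converts the count into an $L^2$-estimate on a locally symmetric space using Harish-Chandra's $\Xi$ function, and then applies a quantitative form of property (T). See \cite{GK} for the general framework. The other known route in higher rank is through density theorems for automorphic forms, such as Blomer's (\cite{Blomer}). In this way Theorem~\ref{thm:Sarnak} was extended to $\SL_N$ by Assing--Blomer, Jana--Kamber and Assing--Blomer--Nelson (\cite{AB,JK,ABN}), and the action on complete flags was treated by Assing (\cite{Assing}).

Our proof neither uses nor yields a fixed point count or a density theorem. The only results it quotes are the existence of reduced lattice bases, the Schwartz--Zippel bound, and Parseval's identity on $\F^n$.

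The individual tools are known. The polynomial argument behind Theorem~\ref{thm:Kakeya} is Dvir's, in the form due to Alon and Tao (see \cite{Dvir}). A related passage from one good point to a random point underlies the mergers of Dvir and Wigderson (\cite{DW}). Building a matrix from its first $N-1$ rows appears in \cite{Sarnak,KV}, and finishing with a spectral gap appears in \cite{KL,GK}. The gap we need is essentially that of Margulis (\cite{Margulis}), and we prove it by the Fourier method of Gabber--Galil, Burger and Shalom (\cite{GG,Burger,Shalom}). What appears to be new is the reduction of optimal lifting to a single target by means of Kakeya sets.

\subsection*{Structure of the article}
Section~\ref{sec:Kakeya} proves Theorem~\ref{thm:Kakeya}. Section~\ref{sec:main} deduces Theorem~\ref{thm:main}, and so completes the proof of Theorem~\ref{thm:KL}.

Section~\ref{sec:flags} is a supplement. It applies the same method to the action of $\SL_3(\Z)$ on flags, this time quoting property (T).

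\section{Proof of Theorem~\ref{thm:Kakeya}}\label{sec:Kakeya}

Fix $v\in\F^n$ and consider
\[
L_v=\left\{(\sigma v+t\,\sigma u,\ t):\sigma\in\Sigma,\ t\in\F\right\}\subset\F^{n+1}.
\]
This is a Kakeya-type set, as it contains a line in each of the directions $(\sigma u,1)$. We claim that
\begin{equation}\label{eq:Kakeya}
|L_v|\ge\frac{(\delta q)^{n+1}}{(n+1)!}.
\end{equation}

Let $D$ be the largest integer smaller than $\delta q$. The polynomials over $\F$ of degree at most $D$ in $n+1$ variables form a space of dimension $\binom{D+n+1}{n+1}\ge(\delta q)^{n+1}/(n+1)!$. So if \eqref{eq:Kakeya} fails, some non-zero polynomial $F$ of degree $d\le D$ vanishes on $L_v$. Let $H$ be its homogeneous part of degree $d$.

For $\sigma\in\Sigma$, the polynomial $F(\sigma v+t\,\sigma u,t)$ in the variable $t$ has $q$ roots and degree at most $d<q$, so it is zero. Its coefficient of $t^d$ is $H(\sigma u,1)$. Hence $H(\cdot,1)$ vanishes on $\Sigma u$, which has at least $\delta q^n$ points. But $H(\cdot,1)$ is a non-zero polynomial, since $H$ is homogeneous and non-zero. By the Schwartz--Zippel bound (\cite[Theorem~6.13]{LN}), a non-zero polynomial of degree at most $d$ has at most $dq^{n-1}<\delta q^n$ zeros in $\F^n$. This contradiction proves \eqref{eq:Kakeya}.

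Slicing by the last coordinate gives $|L_v|=\sum_{t\in\F}|\Sigma(v+tu)|$. Summing over $v$,
\[
q\sum_{v\in\F^n}|\Sigma v|=\sum_{v\in\F^n}|L_v|\ge q^n\,\frac{(\delta q)^{n+1}}{(n+1)!},
\]
which is the theorem. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We begin with the target $\boldsymbol1$. Recall Hermite's theorem (see, e.g., \cite[Section~1]{LLL}): a Euclidean lattice of rank $n$ and covolume $V$ has a basis in which the product of the lengths is $\ll V$.

\begin{lem}\label{lem:target}
There is a constant $C$ such that $(x,\boldsymbol1)\in E_{Cq^{1/N}}$ for at least half of the points $x\in P_q$.
\end{lem}

\begin{proof}
Let $\Lambda_x$ be the lattice of row vectors in $\Z^N$ which annihilate $x$ modulo $q$. It has index $q$ in $\Z^N$. Put $R=q^{1/N}/6$. There are at most $(3R)^N\le q/2$ non-zero $r\in\Z^N$ with $\n{r}_\infty\le R$. Each is non-zero modulo $q$, so it lies in $\Lambda_x$ for a proportion less than $1/q$ of the points $x$. Thus for at least half of the points $x$, every non-zero vector of $\Lambda_x$ has norm greater than $R$.

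For such $x$, Hermite's theorem gives a basis $b_1,\dots,b_N$ of $\Lambda_x$ with
\[
\n{b_i}_\infty\ll q/R^{N-1}\ll q^{1/N}.
\]
Its determinant is $\pm q$, so it is linearly dependent modulo $q$. After reordering, there are therefore integers $0\le a_i<q$ such that
\[
r=\frac1q\Big(b_N-\sum_{i<N}a_ib_i\Big)\in\Z^N.
\]
The matrix $\gamma$ with rows $b_1,\dots,b_{N-1},\pm r$ has determinant $1$ for one choice of the sign, and $\n{\gamma}_\infty\ll q^{1/N}$. Its first $N-1$ rows annihilate $x$, so $\gamma x=\boldsymbol1$.
\end{proof}

Put $T_0=Cq^{1/N}$. We next pass to a positive proportion of all pairs.

\begin{lem}\label{lem:positive}
We have $|E_{T_0}|\gg q^{2N-2}$.
\end{lem}

\begin{proof}
Let
\[
\Sigma=\left\{\lambda\gamma^{-1}\bmod q:\ \lambda\in\F,\ \gamma\in\Gamma,\ \n{\gamma}_\infty\le T_0\right\}.
\]
If $v$ spans the line $y$, then $\Sigma v$ is the union of the lines $x$ with $(x,y)\in E_{T_0}$. So $|\Sigma e_N|\ge q^N/2$ by Lemma~\ref{lem:target}. By Theorem~\ref{thm:Kakeya}, there are $\gg q^{2N}$ pairs of vectors $(w,v)$ with $w\in\Sigma v$. Each of them lies in $x\times y$ for some $(x,y)\in E_{T_0}$, and $|x\times y|=q^2$.
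\end{proof}

It remains to pass from a positive proportion to almost all. Let $U\subset P_q$ be the affine chart of points $(z_1:\dots:z_{N-1}:1)$. Identify $U\times U$ with $\F^n$, where $n=2N-2$, and let $\mu$ be the uniform probability measure on it.

For $i<N$ and $j\ne i$, the elementary matrix which adds the $j$-th coordinate to the $i$-th preserves $U$. It acts on $U$ as the translation $z_i\mapsto z_i+1$ if $j=N$, and as the shear $z_i\mapsto z_i+z_j$ if $j<N$. Let $\Omega$ be the set of permutations of $U\times U$ given by applying one such matrix to one of the two factors.

\begin{lem}[Expansion Lemma]\label{lem:expansion}
There is a constant $0<\kappa<1$ such that for every $A\subset U\times U$, some $s\in\Omega$ satisfies
\[
\mu(sA\setminus A)\ge\kappa\,\mu(A)(1-\mu(A)).
\]
\end{lem}

\begin{proof}
Let $f=1_A-\mu(A)$ and $\eta=\max_{s\in\Omega}\n{f\circ s-f}_2$, with norms in $L^2(\mu)$. Since $\n{f}_2^2=\mu(A)(1-\mu(A))$ and $\n{f\circ s-f}_2^2=2\mu(sA\setminus A)$, we must show that $\n{f}_2\ll\eta$.

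Write $f(z)=\sum_{\xi\in\F^n}\hat f(\xi)e(\xi\cdot z/q)$, where $e(\theta)=\exp(2\pi\sqrt{-1}\,\theta)$, and represent the coordinates of $\xi$ by integers in $(-q/2,q/2]$. Note that $\hat f(0)=0$. For a set $X$ of frequencies let $m(X)=(\sum_{\xi\in X}|\hat f(\xi)|^2)^{1/2}$. Put $M=4n^2$, and cover the non-zero frequencies by
\[
X_0=\left\{\xi:\n{\xi}_\infty\ge\frac q{6M}\right\},\qquad
X_i=\left\{\xi:0<|\xi_i|=\n{\xi}_\infty<\frac q{6M}\right\}\quad(1\le i\le n).
\]

The translation in $z_i$ multiplies $\hat f(\xi)$ by $e(\xi_i/q)$. Every $\xi\in X_0$ has a coordinate with $|e(\xi_i/q)-1|\gg1$, so Parseval's identity gives $m(X_0)\ll\eta$.

Now fix $1\le i\le n$. As $N\ge3$, the set $\Omega$ contains a shear $s\colon z_i\mapsto z_i+z_j$ for some $j\ne i$. Composing $f$ with $s$ permutes its Fourier coefficients by the dual shear $s_*\colon\xi_j\mapsto\xi_j+\xi_i$. By Parseval's identity, $|m(s_*X)-m(X)|\le\eta$ for every $X$. The sets $s_*^{3k}X_i$, $0\le k<M$, are disjoint: no reduction modulo $q$ occurs in forming them, and on the $k$-th set $\xi_j/\xi_i\in[3k-1,3k+1]$. So one of them has $m\le\n{f}_2/\sqrt M$, and hence
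\[
m(X_i)\le\frac{\n{f}_2}{2n}+3M\eta.
\]
Altogether $\n{f}_2\le\sum_{i=0}^nm(X_i)\le\frac12\n{f}_2+O(\eta)$, so $\n{f}_2\ll\eta$.
\end{proof}

We can now prove Theorem~\ref{thm:main}. It is trivial when $q$ or $K$ is bounded, so assume that $q$ is large and $K\ge C$. Let
\[
A_k=E_{2^kT_0}\cap(U\times U),\qquad k\ge0.
\]
The pairs outside $U\times U$ make up a proportion at most $2/q$ of $P_q\times P_q$. Hence Lemma~\ref{lem:positive} gives $\mu(A_k)\ge\mu(A_0)\ge c$ for a constant $c>0$.

If $\gamma x=y$ and $g$ is one of our elementary matrices, then $\gamma g^{-1}$ sends $gx$ to $y$, and $g\gamma$ sends $x$ to $gy$. Both matrices have norm at most $2\n{\gamma}_\infty$. Therefore $A_k\cup sA_k\subset A_{k+1}$ for all $s\in\Omega$, and Lemma~\ref{lem:expansion} gives
\begin{equation}\label{eq:iteration}
1-\mu(A_{k+1})\le(1-\kappa c)(1-\mu(A_k)).
\end{equation}
Define $\tau>0$ by $2^{-\tau}=1-\kappa c$, and take the largest $k$ with $2^kC\le K$. Then $A_k\subset E_{Kq^{1/N}}$, so
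\[
1-\frac{|E_{Kq^{1/N}}|}{|P_q|^2}\le2^{-k\tau}+\frac2q\ll K^{-\tau}+q^{-1}.
\]
This proves Theorem~\ref{thm:main}, and with it Theorem~\ref{thm:KL}. \qed

\section{Optimal Lifting for Complete Flags}\label{sec:flags}

Let $\Gamma=\SL_3(\Z)$, and let $B_q$ be the set of complete flags in $\F^3$, so that $|B_q|\asymp q^3$. With $K=q^\epsilon$, the following recovers \cite[Theorem~5.1]{KL}.

\begin{thm}\label{thm:flags}
There is $\tau>0$ such that for every prime $q$ and every $K\ge1$, all but a proportion $O(K^{-\tau}+q^{-1})$ of the pairs $(x,y)\in B_q\times B_q$ satisfy $\gamma x=y$ for some $\gamma\in\Gamma$ with $\n{\gamma}_\infty\le Kq^{1/2}$.
\end{thm}

We may assume that $q$ is large. Once again we look for one good target.

\begin{lem}\label{lem:flag target}
There is $y_0\in B_q$ such that $\gg q^3$ flags are sent to $y_0$ by elements of $\Gamma$ of norm at most $q^{1/2}$.
\end{lem}

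\begin{proof}
Let $W$ be a positive integer. For primitive $r\in\Z^3$, the lattice $r^\perp\subset\Z^3$ has rank $2$ and covolume $\asymp\n{r}_\infty$, so it has a basis of norm $\ll\n{r}_\infty$. If $\n{r}_\infty\le W$, it therefore has $\ll W^2/\n{r}_\infty$ points in $[1,W]^3$. Summing over $r$, for $0<c<1$ only $O(c^2W^3)$ integer vectors $w\in[1,W]^3$ are orthogonal to a non-zero integer vector of norm at most $cW^{1/2}$. Discard these, and the at most $\sum_{m\ge2}(W/m)^3<W^3/4$ imprimitive vectors. For a small constant $c$, a set $\mathcal W$ of at least $W^3/2$ vectors remains.

For $w\in\mathcal W$, Hermite's theorem gives a basis $r_1,r_2$ of $w^\perp$ of norm $\ll W^{1/2}$, which we order so that $r_1\times r_2=w$. Choose $r_3\in\Z^3$ with $r_3\cdot w=1$. It lies within distance $1$ of the plane of $r_1,r_2$, so after reducing it modulo $w^\perp$ it also has norm $\ll W^{1/2}$. Let $\gamma_w\in\Gamma$ have rows $r_1,r_2,r_3$. Fix $W<q$ with $W\asymp q$ such that all the $\gamma_w$ have norm at most $q^{1/2}/2$.

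For $p=(a:b)\in P^1(\F)$, let $y_p$ be the flag formed by $\boldsymbol1$ and the plane $az_1+bz_2=0$. Then $\gamma_w^{-1}y_p$ is formed by the line through $w$ and the kernel of $ar_1+br_2$. Given $w$, fewer than $q$ other $w'\in\mathcal W$ span the same line modulo $q$. For such $w'$, the pairs $(r_1,r_2)$ and $(r_1',r_2')$ are bases of the same plane over $\F$, so they differ by some $h\in\GL_2(\F)$.

This $h$ is not scalar. Otherwise the two pairs, as vectors in $\Z^6$, would be proportional modulo $q$. Their $2\times2$ minors have absolute value at most $q/2$, so they would be proportional over $\Q$, forcing $w=w'$. Hence $h$ has at most two eigenlines, and $\gamma_w^{-1}y_p=\gamma_{w'}^{-1}y_p$ for at most two of the $q+1$ values of $p$.

By averaging, for some $p$ this equality holds for at most $3|\mathcal W|$ ordered pairs $(w,w')$, the diagonal included. By the Cauchy--Schwarz inequality, $\gamma_w^{-1}y_p$ then takes at least $|\mathcal W|/3\gg q^3$ values.
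\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flags}]
Identify $\F^6$ with the $3\times2$ matrices over $\F$. A matrix $V$ of rank $2$ defines a flag, by its first column and its column space. The matrices defining the same flag are the $\asymp q^3$ matrices $Vb$, with $b\in\GL_2(\F)$ upper triangular. Let $\Sigma$ consist of the maps $V\mapsto\gamma^{-1}Vb$, for such $b$ and for $\gamma\in\Gamma$ with $\n{\gamma}_\infty\le q^{1/2}$.

Lemma~\ref{lem:flag target} and Theorem~\ref{thm:Kakeya} give $\sum_V|\Sigma V|\gg q^{12}$. The $O(q^4)$ matrices of rank less than $2$ contribute $O(q^{10})$, and each pair of flags accounts for at most $q^6$ pairs of matrices. So a positive proportion of the pairs in $B_q\times B_q$ are joined by matrices of norm at most $q^{1/2}$.

Let $\Omega$ now consist of the elementary matrices with off-diagonal entry $\pm1$ in either factor of $\Gamma\times\Gamma$. They generate this group, which has property (T) (\cite[Chapter~1]{BHV}). That is, $\max_{s\in\Omega}\n{sf-f}\gg\n{f}$ for every vector $f$ of a unitary representation without non-zero invariant vectors. As $\Gamma\times\Gamma$ is transitive on $B_q\times B_q$, this applies to the functions of mean zero, and gives Lemma~\ref{lem:expansion} for $B_q\times B_q$. Iterating as in \eqref{eq:iteration} proves the theorem.
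\end{proof}

\end{document}
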